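\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{prop}{}[subsection]
\renewcommand{\theprop}{\thesubsection.\Alph{prop}}
\theoremstyle{definition}
\newtheorem{exmpl}[prop]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ge}{\varepsilon}
\newcommand{\Gd}{\delta}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title{Degree, genus and number of components of real space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14P25, 14H50; Secondary 14J26, 14J28}
\maketitle

\section*{Introduction}

This paper determines all triples $(d,g,r)$ for which projective 3-space
contains a nonsingular real curve of degree $d$ and genus $g$ whose real part
has $r$ components.

The list of pairs $(d,g)$ realized by complex space curves was given by Halphen
\cite{Hal} in 1882, and proved a century later by Gruson and Peskine
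\cite{GP1,GP2}. For a real curve $r\le g+1$. Harnack \cite{Harn} showed that
this bound is attained by plane curves of every degree. Hilbert \cite{Hil} did
the same for twisted curves of the greatest possible genus, which lie on
quadrics. The closest earlier work known to us is that of Pecker \cite{Pe}, who
extended these theorems to curves of a given degree in a projective space of any
dimension. For $d\le6$ and $g\le1$, Mikhalkin and Orevkov \cite{MO} obtained a
much finer classification, up to rigid isotopy. As far as we know, the possible
values of $r$ for arbitrary prescribed $d$ and $g$ have not been found before.

The answer has two parts. All the values $1\le r\le g+1$ occur for every pair in
Halphen's list. The value $r=0$ behaves differently. Besides the evident
condition that $d$ be even, there is an obstruction modulo 8, which comes from
the three-square theorem. For instance, every nonsingular real space curve of
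degree 18 and genus 41 has a real point. We find exactly when this obstruction
applies and show that there is no other.

Curves with real points are built by Harnack's method of successive small
perturbations, with a nodal cubic in the role of his line. They are placed on
real forms of the surfaces used by Gruson and Peskine. Most of the curves
without real points are found on cubic surfaces and on real forms of Mori's
quartics \cite{Mo}. Section \ref{s1} contains the statements and examples.
Sections \ref{s2} and \ref{s3} treat the case $r>0$. Sections \ref{s4} and
\ref{s5} treat the case $r=0$ and can be read independently of them.

\tableofcontents

\section{Statement of the results}\label{s1}

\subsection{Complex space curves}\label{s1.1}
A {\it space curve} is a nonsingular connected algebraic curve $C\subset\C P^3$;
it may lie in a plane. It is {\it real} if it is invariant under complex
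conjugation. By the {\it components} of a real curve we mean those of its real
part $\R C$. A real curve with $\R C=\varnothing$ is called {\it empty}.

For integers $d\ge1$ and $g\ge0$ put
$$n=n(d,g)=\frac{d(d-3)}2+3-3g.$$
We say that the pair $(d,g)$ is
\begin{itemize}
\item of {\it plane type} if $g=\frac12(d-1)(d-2)$;
\item of {\it quadric type} if $d=u+v$ and $g=(u-1)(v-1)$ for some integers
$u,v\ge1$;
\item {\it admissible} if it is of one of these types or $n\ge0$.
\end{itemize}

\begin{prop}[Halphen, Gruson--Peskine \cite{Hal,GP1,GP2}]\label{1.1.A}
A space curve of degree $d$ and genus $g$ exists if and only if $(d,g)$ is
admissible.
\end{prop}

\subsection{Curves with real points}\label{s1.2}
Here Harnack's inequality is the only further restriction.

\begin{prop}[First Main Theorem]\label{1.2.A}
If $(d,g)$ is admissible and $1\le r\le g+1$, then there exists a real space
curve of degree $d$ and genus $g$ with exactly $r$ components.
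\end{prop}

In particular, every admissible pair is realized by an M-curve.

\subsection{Empty curves}\label{s1.3}
We say that $(d,g)$ is of {\it even scroll type} if
$$d=2a-m,\qquad g=\tfrac12(a-1)(a-2)-\tfrac12m(m-1)$$
for some even integers $a>m\ge0$. An admissible pair with even $d$ is called
{\it exceptional} if
$$g\ge\frac{d^2}8,\qquad n\equiv7\pmod 8,$$
and the pair is not of plane, quadric or even scroll type.

\begin{prop}[Second Main Theorem]\label{1.3.A}
An empty real space curve of degree $d$ and genus $g$ exists if and only if $d$
is even and $(d,g)$ is admissible and not exceptional.
\end{prop}

For a given even $d$ there are $d^2/192+O(d)$ exceptional values of $g$, since
the three special types account for only $O(d)$ values.

\begin{exmpl}
The exceptional pair of the least degree is $(18,41)$, with $n=15$. By
\ref{1.2.A} and \ref{1.3.A}, real space curves of this degree and genus can have
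any number of components from 1 to 42, and no other number.
\end{exmpl}

\begin{exmpl}
The pair $(22,63)$ has $g>d^2/8$ and $n=23$, and it is of neither plane nor
quadric type. It is of even scroll type, with $a=14$ and $m=6$. So the scrolls
cannot be omitted from the definition.
\end{exmpl}

\section{Curves on rational surfaces}\label{s2}

\subsection{Base curves}\label{s2.1}
For $0\le j\le9$, denote by $X_j$ the projective plane blown up at $j$ distinct
real points. Let $L$ be the class of a line and $E_1,\dots,E_j$ the exceptional
classes. Denote by $Y$ the surface $P^1\times P^1$ with the standard real
structure. Let $F$ be the class $L-E_1$ on $X_j$, $j\ge1$, or the class $(1,0)$
on $Y$. Blowing up a real point of $Y$ gives $X_2$, and the class $(u,v)$
becomes $u(L-E_1)+v(L-E_2)$.

Let $S$ be one of these surfaces and $K$ its canonical class. A {\it base curve}
on $S$ is an irreducible real curve $B\in|-K|$ which has a solitary node $p$ (a
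real node with conjugate branches) and for which $\cO_B(B)$ is nontrivial. The
last condition is automatic unless $S=X_9$. The set $\R B$ consists of $p$ and a
circle $O$.

The cubic $y^2z=x^2(x-z)$ is a base curve on $X_0$. If we blow up a point of $O$
off the exceptional curves, the strict transform is again a base curve; at most
one position of the ninth point has to be avoided. The image of a base curve
under $X_2\to Y$ is a base curve on $Y$.

\begin{prop}\label{2.1.A}
Let $C\subset S$ be a nonsingular curve such that $C_i\cdot B>0$ for each of its
irreducible components $C_i$. Then $H^1(S,\cO(C))=0$, and every section of
$\cO_B(C+B)$ extends to $S$. If $C$ is connected, every section of $\cO_B(C)$
also extends to $S$.
\end{prop}

\begin{proof}
By adjunction $C_i^2>2g(C_i)-2$, so $H^1(\cO_C(C))=0$. Since $H^1(\cO_S)=0$, we
get $H^1(\cO(C))=0$. If $C$ is connected, then $H^1(\cO(-C))=0$, and hence
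$H^1(\cO(C-B))=0$ by Serre duality. These two groups contain the obstructions to
the extensions.
\end{proof}

Identify the normalization of $B$ with $P^1$ over $\R$, so that the preimages of
$p$ are $(1:\pm i)$. The parametrization $t\mapsto(\cos t:\sin t)$ identifies
$B\smallsetminus p$ with $\C/\pi\Z$, and $O$ with $\R/\pi\Z$. Let $M$ be a real
line bundle of degree $N\ge1$ on $B$. Its real sections are the real binary forms
$f$ of degree $N$ for which $f(1,i)$ lies in a certain real line in $\C$. This
line is the real fiber of $M$ at $p$.

Put $\ell_t=x\sin t-y\cos t$. Since $\ell_t(1,i)=-ie^{it}$, there is a real number
$\theta$ with the following property. A collection $t_1,\dots,t_N$ invariant
under conjugation is the divisor of a real section of $M$ if and only if
\begin{equation}\label{sum}
t_1+\dots+t_N\equiv\theta\pmod\pi.
\end{equation}
In particular, there are exactly $N$ points $q\in O$ with $M\cong\cO_B(Nq)$.

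\begin{prop}\label{2.1.B}
Let $N\ge2$, $q\in O$ and $M\not\cong\cO_B(2q)$. Then $M$ has real sections
$f_0$, $f_1$ such that each of them vanishes at only one point, this point lies
in $O\smallsetminus q$, and $f_0$, $f_1$ have the same sign at $q$ and opposite
signs at $p$.
\end{prop}

\begin{proof}
Rotate the coordinates so that $q=0$, and take $\theta\in(0,\pi]$. The case
$N=2$, $\theta=\pi$ is excluded, so both numbers $\tau_m=(\theta+m\pi)/N$,
$m=0,1$, lie in $(0,\pi)$. Put $f_m=\ell_{\tau_m}^N$. Then
$f_m(1,0)=\sin^N\tau_m>0$ and $f_m(1,i)=(-1)^m(-i)^Ne^{i\theta}$.
\end{proof}

\subsection{Adding the base curve}\label{s2.2}
We use two kinds of position with respect to $B$. A nonsingular real curve $C$ is
called
\begin{itemize}
\item {\it tight} if it is connected and meets $B$ at exactly one point, which
lies on $O$;
\item {\it loose} if it misses $p$, is transversal to $B$, each of its
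irreducible components meets $B$, and $\R C\cap O$ consists of one or two points
lying on the same component of $\R C$.
\end{itemize}

Let $C$ be tight, $s=C\cdot B$, and let $1\le s'\le s$, $s'\equiv s\pmod2$. By
\eqref{sum} and \ref{2.1.A}, an arbitrarily small real perturbation of $C$ meets
$B$ in $s$ distinct points, exactly $s'$ of which are real. In particular, a
tight curve can be made loose without changing the number of its components.

Now let $C'$ be a real curve as in \ref{2.1.A} which misses $p$ and is
transversal to $B$. Put
$$s=C'\cdot B,\qquad M=\cO_B(C'+B),\qquad N=\deg M=s+B^2\ge s.$$
Note that $M\not\cong\cO_B(C')$. Take a real section $f$ of $M$ which does not
vanish on $C'\cap B$ or at $p$, and extend it to a real section $h$ on $S$. Let
$c'=0$ and $b=0$ be real equations of $C'$ and $B$. For small real $\Ge\ne0$ the
equation
\begin{equation}\label{pert}
c'b+\Ge h=0
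\end{equation}
defines a nonsingular connected real curve, which cuts out the divisor of $f$ on
$B$. Its real part is obtained from $\R C'\cup\R B$ as follows. Each point of
$\R C'\cap O$ is smoothed in one of the two ways, according to the sign of $\Ge f$
at that point. The point $p$ either turns into a small oval or disappears,
according to the sign of $\Ge f$ at $p$.

\begin{prop}[Increasing the number of components]\label{2.2.A}
Let $C'$ be a tight curve with $r'$ components, and $1\le k\le s=C'\cdot B$. Then
$|C'+B|$ contains a tight curve with $r'+k$ components.
\end{prop}

\begin{proof}
Let $q$ be the common point of $C'$ and $B$.

Suppose first that $s=1$. Choose $f$ with only one zero, lying in
$O\smallsetminus q$. This is possible by \eqref{sum}; for $N=1$ we use
$M\not\cong\cO_B(q)$. Either smoothing at $q$ joins $O$ and a component of
$\R C'$ into one circle. It remains to choose the sign of $\Ge$ so that $p$ turns
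into an oval.

Now let $s\ge2$. If $N=2$, then $\cO_B(2q)=\cO_B(C')\not\cong M$. Thus
\ref{2.1.B} applies in all cases. Extend its sections $f_0$, $f_1$ to real sections
$h_0$, $h_1$. Choose a disk $U\subset\R S\smallsetminus p$ around $q$ on which
they do not vanish, with coordinates in which $O$ is the axis $y=0$ and $\R C'$
is a graph over this axis.

Let $s'$ be the one of the numbers $k$, $k+1$ which is congruent to $s$ modulo 2.
Then $s'\le s$. Perturb $C'$ so that it is transversal to $B$ and meets $O$ in $s'$
points. In $U$ it is a graph $y=\varphi(x)$, where $\varphi$ has $s'$ simple zeros.
Choose the sign of $\Ge$ so that in $U$ the curve \eqref{pert} lies in the region
$y(y-\varphi(x))<0$. This sign is the same for $h=h_0$ and $h=h_1$.

The $s'-1$ bigons between the graph and the axis give $s'-1$ ovals. The remaining
arc of $O$ and the remaining arc of the component of $\R C'$ form one more circle.
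So, away from $p$, the new curve has $r'+s'-1$ components. For exactly one of
$h_0$, $h_1$ the point $p$ gives an additional oval. We choose $h$ so that this
oval is present if $s'=k$ and absent if $s'=k+1$. The resulting curve is tight,
since $f$ has only one zero.
\end{proof}

\begin{prop}[Keeping the number of components]\label{2.2.B}
Let $C'$ be a loose curve with $r'$ components. Suppose that $C'$ is connected or
$C'\cdot B\ge3$. Then $|C'+B|$ contains a connected loose curve with $r'$
components.
\end{prop}

\begin{proof}
Call a real section $f$ of $M$ suitable if its zeros are simple, lie off
$C'\cup\{p\}$, and one or two of them are real. Suitable sections exist by
\eqref{sum}; for $N=1$ we again use $M\not\cong\cO_B(C')$.

Let $A$ be the component of $\R C'$ which meets $O$. It is enough to find a
suitable $f$ for which $A\cup O$ is smoothed into a single circle for both signs
of $\Ge$. Indeed, we then choose $\Ge$ so that $p$ disappears. The real zeros of
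$f$ lie on this circle, so the new curve is loose.

If $A\cap O$ is one point, any suitable $f$ will do. Let $A\cap O=\{q_1,q_2\}$. A
smoothing at $q_i$ matches the two arcs of $A$ with the two arcs of $O$. We get
two circles if the matchings at $q_1$ and $q_2$ agree, and one circle otherwise.
So it is enough to find two suitable sections with opposite signs at $q_1$ and the
same sign at $q_2$.

We first find a real section with simple zeros, at most two of them real, which
vanishes at $q_1$ and not at $q_2$ or $p$. If $N\ge3$, prescribe the real zeros and
satisfy \eqref{sum} by the choice of the conjugate pairs of zeros. If $N=2$, then
$\cO_B(C')=\cO_B(q_1+q_2)$, so the section of $M$ which vanishes at $q_1$ does not
vanish at $q_2$. In this case $C'$ is connected, and a small perturbation of $C'$
moving $q_1$ makes the zeros of this section distinct.

Now move the zeros slightly off $C'$, preserving their sum. Moving the zero $q_1$
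along $O$ in one direction or in the other, we get the two sections required.
\end{proof}

\subsection{Initial curves}\label{s2.3}
The induction will start from the following two families.

\begin{prop}\label{2.3.A}
For any base curve, each of the following classes contains a tight curve of
genus $0$, which therefore has one component: $L$ and $2L$ on $X_0$; $F$ and
$L+mF$, $m\ge1$, on $X_1$; $F$ and $(u,1)$, $u\ge1$, on $Y$.
\end{prop}

\begin{proof}
Let $\Gd$ be such a class and $s=\Gd\cdot B$. Its general member is a nonsingular
rational curve. By \ref{2.1.A} and \eqref{sum}, there are $s$ points $q\in O$ for
which some real member cuts out $sq$ on $B$. In the classes $L$ and $F$ all
members are nonsingular.

A singular member of $|2L|$ contains a line. If it cuts out $6q$, then
$\cO_B(L)\cong\cO_B(3q)$. This holds for only three of the six points. In the
remaining classes a singular member contains a fiber of class $F$, which forces
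$\cO_B(F)\cong\cO_B(2q)$. This holds for at most two of the $s\ge4$ points.
\end{proof}

\begin{prop}\label{2.3.B}
Let $\Gd=-K+kF$, where either $k\ge2$, or $k=0$ and $S\ne X_9$. This class has
genus $k+1$. For $1\le r\le k+2$ one can choose the blown up points and the base
curve so that $\Gd$ contains a connected curve with $r$ components which is tight
or loose, and is tight if $r=k+2$.
\end{prop}

\begin{proof}
If $k=0$, take $b+\Ge h=0$, where $h|_B$ has only one zero, lying on $O$. Such an
$h$ exists since $B^2>0$ and $H^1(\cO_S)=0$. The two signs of $\Ge$ give $r=1$ and
$r=2$.

Let $k\ge2$. On $X_1$ or $Y$ choose a fiber $F_0$ of class $F$ tangent to $O$ at a
point $q$. Choose all further blown up points off $F_0$. The bundle
$M=\cO_B(\Gd)$ has degree at least 4. Take $h_0$, $h_1$ and $U$ as in the proof of
\ref{2.2.A}, now with coordinates in which the fibers are the lines
$y=\mathrm{const}$ and $O$ is the parabola $y=x^2$.

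Let $0\le k'\le k$ and $k'\equiv k\pmod 2$. Let $C'$ consist of $k'$ real fibers
$y=y_i$, where $0<y_1<\dots<y_{k'}$, and of $(k-k')/2$ general conjugate pairs of
fibers, all close to $F_0$. If $k'>0$, choose the sign of $\Ge$ so that the boundary
of the region $x^2<y<y_1$ turns into an oval. Then for each $1\le i<k'$ the strip
between $y=y_i$ and $y=y_{i+1}$ contains one circle of the new curve. It bounds
the part of the strip inside the parabola if $i$ is even, and the complementary
part if $i$ is odd. One more circle runs along the rest of $O$. Thus there are
$k'+1$ components away from $p$, and this also holds for $k'=0$.

By the choice between $h_0$ and $h_1$, we get tight curves with $k'+1$ and $k'+2$
components. This gives all the values of $r$, except $r=1$ for odd $k$. For this
value apply \ref{2.2.B} to the curve $C'$ with $k'=1$.
\end{proof}

\subsection{Curves in standard classes}\label{s2.4}
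A class $aL-\sum m_iE_i$ on $X_j$ is called {\it standard} if
$$m_1\ge\dots\ge m_j\ge1,\qquad a\ge m_1+m_2+m_3,$$
where $m_i=0$ for $i>j$. A class $(u,v)$ on $Y$ is standard if $u\ge v\ge0$.
For a standard class $\Gd$ on $X_j$ we have
$-K\cdot\Gd\ge3(m_1+m_2+m_3)-\sum m_i\ge0$. Hence, on any of our surfaces, a
nonzero standard class has $-K\cdot\Gd>0$ unless it is a multiple of $-K$ on $X_9$.

\begin{prop}\label{2.4.A}
Let $\Gd$ be a standard class of arithmetic genus $g$, with $-K\cdot\Gd>0$, which
is not of the form $kF$, $k\ge2$. Let $1\le r\le g+1$. Then the blown up points can
be chosen so that $\Gd$ contains a nonsingular connected real curve with $r$
components.
\end{prop}

\begin{proof}
We prove in addition that $g\ge0$ and that, for a suitable base curve, the curve
can be taken tight or loose, and tight if $r=g+1$. These positions are preserved
when a point of $O$ off the curve is blown up. The proof is by induction on $a$,
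where $a=u+v$ on $Y$.

A class on $X_2$ with $a=m_1+m_2$ comes from the class $(m_1,m_2)$ on $Y$, and we
replace it by the latter. The classes of \ref{2.3.A} are already settled. There
remain the following cases:
\begin{itemize}
\item $S=X_0$ and $a\ge3$;
\item $S=X_1$ and $a\ge m_1+2$;
\item $S=X_2$ and $a\ge m_1+m_2+1$;
\item $S=X_j$ with $j\ge3$;
\item $S=Y$ and $v\ge2$.
\end{itemize}
In each of them $\Gd'=\Gd+K$ becomes standard after the points of multiplicity
zero are omitted. If $\Gd'=kF$ with $k=0$ or $k\ge2$, apply \ref{2.3.B}.

Otherwise $s=-K\cdot\Gd'>0$, because $\Gd$ is not a multiple of $-K$ on $X_9$. So
the induction hypothesis applies to $\Gd'$, whose genus is $g'=g-s$. We construct a
curve $C'$ in $\Gd'$, and then choose the omitted points on $O$ off $C'$. If
$r\le g'+1$, take $C'$ loose with $r$ components and apply \ref{2.2.B}. If
$r>g'+1$, take $C'$ tight with $g'+1$ components and apply \ref{2.2.A} with
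$k=r-g'-1$.
\end{proof}

\section{Space curves with real points}\label{s3}

\subsection{The surfaces of Gruson and Peskine}\label{s3.1}
We need the existence part of \ref{1.1.A} in the form in which it is proved in
\cite{GP2}; see also \cite{Hart}.

\begin{prop}[Gruson--Peskine]\label{3.1.A}
Let $g\ge1$ and $n(d,g)\ge0$. There exist a complex surface $S$, a complete linear
system $|H|$ of dimension $3$ on it, and a nonsingular connected curve
$C\subset S$ of genus $g$, such that $C\cdot H=d$ and $|H|$ embeds $C$. The pair
$(S,H)$ is of one of two kinds:
\begin{enumerate}
\item $S$ is a nonsingular cubic surface, thus the plane blown up at $j=6$ points,
and $H=-K$;
\item $S$ is the plane blown up at $j=9$ points of a nonsingular cubic $\Gamma$,
the classes of these points and of a line are linearly independent in
$\Pic\Gamma$, and $H=4L-2E_1-E_2-\dots-E_9$.
\end{enumerate}
In the second case the image of $S$ is a quartic with a double line, and $\Gamma$
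is mapped two-to-one onto this line.
\end{prop}

In both cases $\chi(\cO(H))=4$, so $H^1(S,\cO(H))=0$.

\begin{prop}\label{3.1.B}
We have $-K\cdot C>0$. Moreover, $S$ can be presented as the plane blown up at $j$
distinct points in such a way that the class of $C$ is standard after the points
of multiplicity zero are omitted.
\end{prop}

\begin{proof}
In the first case $-K$ is ample. In the second case the restriction
$\Pic S\to\Pic\Gamma$ is injective, so every irreducible curve other than $\Gamma$
meets $\Gamma$. Also $C\ne\Gamma$. Hence $-K\cdot C>0$ in both cases. For the same
reason, in any presentation of $S$ no three of the blown up points are collinear.

Write the class of $C$ as $aL-\sum m_iE_i$ with $m_1\ge\dots\ge m_j$. Since
$g\ge1$, we have $a>0$ and $m_j\ge0$. If $a<m_1+m_2+m_3$, the quadratic
transformation centered at the first three points gives another presentation with
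distinct points and a smaller $a$. This can be repeated only finitely many times.
\end{proof}

\subsection{Proof of Theorem \ref{1.2.A}}\label{s3.2}
For pairs of plane or quadric type, apply \ref{2.4.A} to $X_0$ or to $Y$, the
latter embedded as a hyperboloid. This includes all pairs with $g=0$.

Now let $g\ge1$ and $n\ge0$. Take $S$, $H$, $C$ from \ref{3.1.A}, with the
presentation of \ref{3.1.B}, and let $\Gd$ be the class of $C$. For a collection
$u$ of $j$ distinct points of the plane, let $S_u$ be the corresponding blow-up.
Define $\Gd$ and $H$ on $S_u$ by the same coordinates in the basis
$L,E_1,\dots,E_j$. Both classes have positive intersection with $L$, so their
groups $H^2$ vanish.

Over the Zariski open set where $H^1(S_u,\Gd)=0$, the spaces $H^0(S_u,\Gd)$ form a
vector bundle. Its total space $V$ is a nonsingular irreducible variety defined
over $\R$. Let $W\subset V$ consist of the pairs $(u,c)$ such that the curve $c=0$
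is nonsingular and connected, $H^1(S_u,H)=0$, and the sections of $H$ on $S_u$
embed this curve. Where $H^1(S_u,H)=0$, these sections form a vector bundle of
rank 4. Therefore $W$ is Zariski open. It is nonempty by \ref{3.1.A}; here the
vanishing of $H^1(S,\Gd)$ follows from $-K\cdot C>0$ as in \ref{2.1.A}.

By \ref{2.4.A}, there is a real pair $(u_0,c_0)$ defining a nonsingular connected
curve with $r$ components. (The points of multiplicity zero are chosen real and
off the curve.) By \ref{2.1.A} this pair lies in $V$. All nearby real points of $V$
also define curves with $r$ components. They form a Zariski dense set, since $V$ is
nonsingular and irreducible. So one of them lies in $W$. A real basis of
$H^0(S_u,H)$ embeds the corresponding curve in $P^3$ as required.\qed

\section{Construction of empty curves}\label{s4}

In this Section we prove the existence part of \ref{1.3.A}. Throughout, $d$ is
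even.

\subsection{Planes, quadrics and scrolls}\label{s4.1}
For a divisor class $D$ on a real surface, denote the conjugate class by $\bar D$.

\begin{prop}\label{4.1.A}
If $|D|$ has no base points and $(D+\bar D)^2>0$, then $|D+\bar D|$ contains a
nonsingular connected empty real curve.
\end{prop}

\begin{proof}
Let $s_i$ be a basis of the sections of $D$, and $\bar s_i$ the conjugate sections
of $\bar D$. The real section $\sum s_i\bar s_i$ has no real zeros. The same holds
for all nearby real sections. By Bertini's theorem a general one defines a
nonsingular connected curve.
\end{proof}

\begin{prop}\label{4.1.B}
Every pair of plane, quadric or even scroll type with even $d$ is realized by an
empty space curve.
\end{prop}

\begin{proof}
For the plane type take $x^d+y^d+z^d=0$.

The quadric $x_0^2+x_1^2+x_2^2+x_3^2=0$ has no real points. So a line on it is
disjoint from its conjugate, and they belong to the same ruling. Hence the classes
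$(2,0)$, $(0,2)$ and $(1,1)$ contain real divisors. The same is true of $(u,v)$
when $u+v$ is even. A general real member of this class settles the quadric type.

For the even scroll type, apply \ref{4.1.A} to $D=\frac12(aL-mE_1)$ on the plane
blown up at one real point. Embed this surface in $P^4$ by $|2L-E_1|$. A general
real projection embeds the curve in $P^3$.
\end{proof}

\subsection{Cubic surfaces and sums of three squares}\label{s4.2}
Consider the Picard lattice of a cubic surface, with the basis $L,E_1,\dots,E_6$ and
the hyperplane class $H=3L-\sum E_i$. For a class $\Gd$ of degree $d=\Gd\cdot H$
and arithmetic genus $g$, adjunction gives
\begin{equation}\label{n}
2n(d,g)=d^2-3\Gd^2.
\end{equation}
We write $n(\Gd)$ for this value of $n$. Put $\alpha_i=E_{2i-1}-E_{2i}$ for
$i=1,2,3$. The classes orthogonal to these three roots are
\begin{equation}\label{sym}
\Gd=aL-\sum_{i=1}^3c_i(E_{2i-1}+E_{2i}).
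\end{equation}

\begin{prop}\label{4.2.A}
For a class \eqref{sym}, the number $n(\Gd)$ is a sum of three squares of integers.
Conversely, let $n$ be a sum of three squares, $d$ even, and $n\equiv2d^2\pmod3$.
Then there is a class \eqref{sym} of degree $d$ with $n(\Gd)=n$. In it $a$ is even,
and if $4\mid n$, then all $c_i$ are even too.
\end{prop}

\begin{proof}
Put $w=a-c_1-c_2-c_3$, so that $d=a+2w$. Put
$$x_1=w+c_3-c_2,\qquad x_2=w+c_1-c_3,\qquad x_3=w+c_2-c_1.$$
Expanding \eqref{n}, we find
$$n(\Gd)=3w^2+\sum_{i<k}(c_i-c_k)^2=x_1^2+x_2^2+x_3^2.$$

Conversely, let $n=x_1^2+x_2^2+x_3^2$. If $3\mid d$, then all or none of the $x_i$
are divisible by 3, and we change signs so that $x_1\equiv x_2\equiv x_3\pmod3$.
Otherwise exactly one of them is divisible by 3, and we arrange that
$(x_1,x_2,x_3)\equiv(0,d,-d)\pmod3$. In both cases
$$w=\frac{x_1+x_2+x_3}3,\qquad c_i=\frac{d+x_{i+1}-x_{i+2}}3-w,\qquad a=d-2w$$
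are integers, the indices being taken modulo 3. These formulas invert the previous
ones. If $4\mid n$, then all $x_i$ are even, and hence so are $w$ and the $c_i$.
\end{proof}

\begin{prop}\label{4.2.B}
If $d$ is even, $g\ge d^2/8$, $n\ge0$ and $n\not\equiv7\pmod8$, then some
nonsingular real cubic surface contains an empty space curve of degree $d$ and
genus $g$.
\end{prop}

\begin{proof}
The assumptions give $0\le8n\le d^2-12d+24<(d-6)^2$. They cannot hold for $d=2$, so
$d\ge10$.

Let $\Gd$ be any class of degree $d$ with $n(\Gd)=n$, and let $\ell$ be a line on the
cubic. The classes $3\Gd-dH$ and $3\ell-H$ lie in the negative definite lattice
$H^\perp$. Their squares are $-6n$ and $-12$, and their product is
$9\Gd\cdot\ell-3d$. By the Cauchy--Schwarz inequality,
$|3\Gd\cdot\ell-d|\le\sqrt{8n}<d-6$. Thus
\begin{equation}\label{three}
\Gd\cdot\ell\ge3.
\end{equation}
A class on a cubic surface which is nonnegative on all 27 lines has no base points.
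By \ref{4.1.A}, it is enough to write some such $\Gd$ as $D+\bar D$, with $D$
nonnegative on the lines. Note that $n(d,g)\equiv2d^2\pmod3$.

Suppose that $4\nmid n$. By the three-square theorem $n$ is a sum of three squares.
Take $\Gd$ from \ref{4.2.A}. Blow up three general conjugate pairs of points, so that
$\bar E_{2i-1}=E_{2i}$. Put
$$D=\frac12\Bigl(\Gd-\sum_{c_i\text{ odd}}\alpha_i\Bigr).$$
This class is integral and $D+\bar D=\Gd$. Since $|\alpha_i\cdot\ell|\le1$, inequality
\eqref{three} gives $D\cdot\ell\ge0$.

Suppose that $n=4m$. One of the numbers $m$, $m-3$, $m-6$ is a sum of three squares.
Indeed, if $m$ is not, then either $m\equiv7\pmod8$ and $m-6\equiv1\pmod8$, or $m$ is
a positive multiple of 4 and $m-3\equiv1\pmod4$. So $n-12\lambda$ is a sum of three
squares for some $\lambda\in\{0,1,2\}$. Let $\Gd_0$ be the class which \ref{4.2.A}
provides for $d$ and $n-12\lambda$. Put
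$$\Gd=\Gd_0+2\sum_{i\le\lambda}\alpha_i.$$
This class has degree $d$, satisfies $n(\Gd)=n$, and is divisible by 2. Blow up six
general real points and take $D=\Gd/2$.
\end{proof}

\subsection{Quartic surfaces}\label{s4.3}
The remaining range is covered by a real version of the following theorem.

\begin{prop}[Mori \cite{Mo}; see also \cite{Kn}]\label{4.3.A}
If $d>0$, $0\le g<d^2/8$ and $(d,g)\ne(5,3)$, then there is a nonsingular complex
quartic surface $X'$ containing a space curve $C$ of degree $d$ and genus $g$, with
$\Pic X'=\Z H\oplus\Z C$, where $H$ is the hyperplane class.
\end{prop}

\begin{prop}\label{4.3.B}
If $d$ is even and $0\le g<d^2/8$, then some nonsingular real quartic surface without
real points contains a real space curve of degree $d$ and genus $g$.
\end{prop}

\begin{proof}
Let $U$ be the hyperbolic plane with the standard basis $e,f$. Let $T=U'\oplus E_8$,
where $U'$ is a hyperbolic plane with the basis $e',f'$ and $E_8$ is negative definite.
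On the K3 lattice $\Lambda=U\oplus T\oplus T$ consider the involution
$$c(x,y,z)=(-x,z,y).$$
Denote its invariant and anti-invariant sublattices by $\Lambda_+$ and $\Lambda_-$.
For $y\in T$ put $y^-=(0,y,-y)$. Define
$$H=(e'+f')^-,\qquad C=\tfrac d2\,(e')^-+w,$$
where $w$ is chosen as follows. If $g$ is even, $w=e+(g-1)f$. If $g$ is odd,
$w=2e+2kf+\rho^-$, where $\rho\in E_8$ has square $-2$ or $-4$ and
$8k+2\rho^2=2g-2$. Then
$$H^2=4,\qquad H\cdot C=d,\qquad C^2=2g-2.$$
The vector $w$ is primitive, so $H$ and $C$ span a primitive sublattice
$P\subset\Lambda_-$. It has signature $(1,1)$ and is isometric to $\Pic X'$.

Both $\Lambda_+$ and $P^\perp\cap\Lambda_-$ have signature $(1,9)$. In their real spans
choose very general vectors $\omega_+$ and $\omega_-$ with equal positive squares. By
the surjectivity of the period map, there is a marked K3 surface $X$ with period
$\omega_++i\omega_-$. It has $\Pic X=P$.

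No root of $P$ is orthogonal to $H$, since $H$ is ample on $X'$. After changing the
marking by a sign and by reflections in roots of $P$, we may assume that $H$ is ample on
$X$. The Picard lattice of a K3 surface, together with an ample class, determines which
classes are very ample and which contain nonsingular irreducible curves \cite{SD}.
Hence $|H|$ embeds $X$ as a quartic, and a general member of $|C|$ is nonsingular and
irreducible.

The isometry $c$ conjugates the period and sends $H$ to $-H$. By the Torelli theorem it
is induced by an antiholomorphic involution of $X$, also denoted by $c$. Since
$\Lambda_+\cong U(2)\oplus E_8(2)$, this involution has no fixed points \cite{Ni}.

It remains to show that the line bundles $H$ and $C$ are real. Each of them is
isomorphic to its conjugate. So it has an antiholomorphic lift $\tau$ of $c$, which can
be scaled so that $\tau^2=\pm1$. We must exclude $\tau^2=-1$.

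If $\tau^2=-1$, the cohomology groups of the bundle are quaternionic vector spaces, and
its Euler characteristic is even. For even $g$ this excludes the bundle $C$, since
$\chi(\cO(C))=g+1$.

The class $H$, and the class $C$ for odd $g$, have the form $x-c(x)$ with $x\in\Lambda$.
As a smooth bundle, a line bundle of such a class is $A\otimes\overline{c^*A}$ with
$c_1(A)=x$. So it has a smooth antilinear lift $\tau_0$ of $c$ with $\tau_0^2=1$. Since
$X$ is simply connected, $\tau=e^\psi\tau_0$ for a smooth function $\psi$. If
$\tau^2=-1$, the function $\psi+\overline{\psi\circ c}$ is a constant odd multiple of
$\pi i$. But its values at $z$ and $c(z)$ are complex conjugate, a contradiction.

Thus a real basis of the sections of $H$ embeds $X$ as a real quartic, and a general
real member of $|C|$ is the required curve.
\end{proof}

Every admissible pair with even $d$ which is not exceptional is covered by \ref{4.1.B},
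\ref{4.2.B} or \ref{4.3.B}.

\section{The obstruction}\label{s5}

\subsection{Reduction to cubic surfaces}\label{s5.1}
This step does not involve the real structure.

\begin{prop}\label{5.1.A}
A space curve $C$ of even degree $d$ and genus $g\ge d^2/8$ with odd $n(d,g)$ lies on a
surface of degree at most $3$.
\end{prop}

\begin{proof}
If $d\le12$, the Riemann--Roch and Clifford theorems give
$$h^0(\cO_C(3))\le\max\{3d+1-g,\ \tfrac32d+1\}\le19,$$
while cubic forms make up a space of dimension 20.

Let $d>12$, and suppose that $C$ lies on no cubic. Halphen's bound for such curves
\cite{GP1} gives $g\le d^2/8-1/2$ if $d\equiv2\pmod4$, and $g\le d^2/8+1$ if $4\mid d$.
Thus $d=4m$ with $m\ge4$. For $g=2m^2+1$ the number $n=2m^2-6m$ is even. So $g=2m^2$.

Let $Z$ be a general plane section of $C$, and let $(z_i)_{i\ge0}$ be the first
difference of its Hilbert function. We use three known facts.
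\begin{enumerate}
\item Since $d>12$ and $C$ lies on no cubic surface, $Z$ lies on no cubic curve
\cite{La}. So $z_i=i+1$ for $i\le3$.
\item The points of $Z$ are in uniform position, and if $0<z_i<z_{i-1}$, then
$z_{i+1}<z_i$ \cite{Harr}.
\item Castelnuovo's inequality holds: $g\le\sum_{k\ge2}\sum_{i\ge k}z_i$ \cite{Harr}.
\end{enumerate}
Let $(b_i)=(1,2,3,4,\dots,4,3,2,1)$ be the corresponding sequence for a complete
intersection of type $(4,m)$. Its last nonzero term is $b_{m+2}$, and the double sum in
(3) for it equals $2m^2+1$. Put $\Delta_k=\sum_{i\ge k}(b_i-z_i)$. By (3),
\begin{equation}\label{delta}
\sum_{k\ge2}\Delta_k\le1.
\end{equation}

Suppose that $z\ne b$. The two sequences have the same sum, so there is a least $j$ with
$z_j<b_j$, and $4\le j\le m+2$. Then $z_j<z_{j-1}$. By (2), $z_i<b_i$ for
$j\le i\le m+2$, and $z_i=0$ for larger $i$. Hence all $\Delta_k$ are nonnegative, and
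they are positive for $j\le k\le m+2$. Now \eqref{delta} forces $j=m+2$ and
$\Delta_{m+1}=0$. But then $(z_{m-1},z_m,z_{m+1})=(4,3,3)$, contrary to (2).

So $z=b$. Therefore $Z$ lies on a quartic, and on a curve of degree $m$ not containing
this quartic. The quartic is irreducible: by (1) and uniform position, a reducible or
nonreduced quartic contains at most 11 points of $Z$. Thus $Z$ is a complete
intersection of type $(4,m)$. By Strano's theorem \cite{St}, an integral space curve
which lies on no quadric, and whose general plane section is a complete intersection,
is itself a complete intersection of the same type. This gives $g=2m^2+1$, a
contradiction.
\end{proof}

\subsection{Empty curves on cubic surfaces}\label{s5.2}
We use the following remark. On a nonsingular real projective surface with a real point,
every divisor class invariant under conjugation contains a real divisor. Hence such a
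class has even intersection number with every empty real curve.

\begin{prop}\label{5.2.A}
Let an empty space curve $C$ of degree $d$ and genus $g$ lie on a real cubic surface
$\Sigma$ which is irreducible over $\C$. Then either $n\not\equiv7\pmod8$, or $(d,g)$ is
of even scroll type.
\end{prop}

\begin{proof}
Since $C$ is empty, $d$ is even; in particular $C$ is not a line. A general real line
meets $\Sigma$ in three nonsingular points, one of which is real. So $\Sigma$ has
nonsingular real points.

By the classification of cubic surfaces \cite[Chapter 9]{Do}, there are three cases:
$\Sigma$ is a cone; $\Sigma$ is a projection of the nonsingular cubic scroll in $P^4$;
or $\Sigma$ has at most rational double points.

{\it A cone.} The vertex is real, so $C$ misses it. Let $\gamma\in\{0,1\}$ be the genus
of the normalization of the base cubic. The curve $C$ lifts to the total space of a line
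bundle of degree 3 over this normalization. There it is homologous to $k$ times the zero
section, where $d=3k$. By adjunction, $2g-2=3k^2+k(2\gamma-5)$. Hence $n=(1-\gamma)d$,
which is even.

{\it A projected scroll.} The normalization of $\Sigma$ is the plane blown up at one
point, with the hyperplane class $2L-E_1$. The curve $C$ lifts to an empty real curve of
class $aL-mE_1$, where $a>m\ge0$. The classes $E_1$ and $L$ are invariant under
conjugation. By the remark above $a$ and $m$ are even, so $(d,g)$ is of even scroll type.

{\it Rational double points.} Let $S$ be the minimal resolution of $\Sigma$, and
$\Gd\in\Pic S$ the class of the lift of $C$. The lattice $\Pic S$ with the class $H=-K$
is the one described in Section \ref{s4.2}. Conjugation acts on it by an involution
$\sigma$ fixing $H$, that is, by an element of the Weyl group $W(E_6)$.

Let $I$ be the sublattice of invariant classes. By the remark above,
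$x\mapsto\frac12\Gd\cdot x$ is an integral linear form on $I$. Since $I$ is primitive and
$\Pic S$ is unimodular, this form is given by intersection with some $D\in\Pic S$. The
classes $\Gd$ and $D+\sigma D$ lie in the nondegenerate lattice $I$ and define the same
form on it. So $\Gd=D+\sigma D$.

An involution in a Weyl group is a product of reflections in mutually orthogonal roots
\cite{Ca}. Let $\beta_1,\dots,\beta_k$ be such roots for $\sigma$, and put
$j_i=D\cdot\beta_i$. Then
$$\Gd=2D+\sum j_i\beta_i,\qquad\Gd\cdot\beta_i=0,\qquad\Gd^2=4D^2+2\sum j_i^2.$$
By \eqref{n} and the congruence $D\cdot H\equiv D^2\pmod2$,
$$n=2\bigl((D\cdot H)^2-3D^2\bigr)-3\sum j_i^2\equiv\sum j_i^2\pmod4.$$

Suppose that $n\equiv7\pmod8$. Then $k\ge3$. The group $W(E_6)$ is transitive on triples
of mutually orthogonal roots, because the successive orthogonal root systems $E_6$, $A_5$,
$A_3$ are irreducible. So we may assume that $\beta_i=\alpha_i$ for $i=1,2,3$. Then $\Gd$
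has the form \eqref{sym}. By \ref{4.2.A}, $n$ is a sum of three squares, which is
impossible for $n\equiv7\pmod8$.
\end{proof}

\subsection{End of the proof of Theorem \ref{1.3.A}}\label{s5.3}
Existence was proved in Section \ref{s4}. Conversely, let $C$ be an empty space curve of
degree $d$ and genus $g$. The pair $(d,g)$ is admissible by \ref{1.1.A}. The degree is even,
since a general real plane meets $C$ in conjugate pairs of points.

Suppose that $(d,g)$ is exceptional. A space curve lying on a plane or on a quadric,
singular or not, has a pair $(d,g)$ of plane or quadric type. So $C$ lies on no such
surface. By \ref{5.1.A} it lies on a cubic. The space of cubic forms vanishing on $C$ is
invariant under conjugation, so this cubic can be taken real. It is irreducible, since $C$
lies on no surface of lower degree. This contradicts \ref{5.2.A}.\qed

\begin{thebibliography}{Harn}

\bibitem[Ca]{Ca} R.~W. Carter, \emph{Conjugacy classes in the Weyl group}, Compositio
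Math. \textbf{25} (1972), 1--59.

\bibitem[Do]{Do} I.~V. Dolgachev, \emph{Classical algebraic geometry: a modern view},
Cambridge University Press, 2012.

\bibitem[GP1]{GP1} L.~Gruson and C.~Peskine, \emph{Genre des courbes de l'espace
projectif}, Algebraic geometry (Troms\o, 1977), Lecture Notes in Math. 687, Springer,
1978, 31--59.

\bibitem[GP2]{GP2} L.~Gruson and C.~Peskine, \emph{Genre des courbes de l'espace
projectif (II)}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{15} (1982), 401--418.

\bibitem[Hal]{Hal} G.~Halphen, \emph{M\'emoire sur la classification des courbes gauches
alg\'ebriques}, J. \'Ecole Polytech. \textbf{52} (1882), 1--200.

\bibitem[Harn]{Harn} A.~Harnack, \emph{\"Uber die Vieltheiligkeit der ebenen
algebraischen Curven}, Math. Ann. \textbf{10} (1876), 189--198.

\bibitem[Harr]{Harr} J.~Harris, \emph{The genus of space curves}, Math. Ann.
\textbf{249} (1980), 191--204.

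\bibitem[Hart]{Hart} R.~Hartshorne, \emph{Genre des courbes alg\'ebriques dans l'espace
projectif (d'apr\`es L.~Gruson et C.~Peskine)}, S\'eminaire Bourbaki, exp. 592,
Ast\'erisque \textbf{92--93} (1982), 301--313.

\bibitem[Hil]{Hil} D.~Hilbert, \emph{\"Uber die reellen Z\"uge algebraischer Curven},
Math. Ann. \textbf{38} (1891), 115--138.

\bibitem[Kn]{Kn} A.~L. Knutsen, \emph{Smooth curves on projective K3 surfaces}, Math.
Scand. \textbf{90} (2002), 215--231.

\bibitem[La]{La} O.~A. Laudal, \emph{A generalized trisecant lemma}, Algebraic geometry
(Troms\o, 1977), Lecture Notes in Math. 687, Springer, 1978, 112--149.

\bibitem[MO]{MO} G.~Mikhalkin and S.~Orevkov, \emph{Real algebraic knots and links of
small degree}, arXiv:1608.03648.

\bibitem[Mo]{Mo} S.~Mori, \emph{On degrees and genera of curves on smooth quartic
surfaces in $P^3$}, Nagoya Math. J. \textbf{96} (1984), 127--132.

\bibitem[Ni]{Ni} V.~V. Nikulin, \emph{Integral symmetric bilinear forms and some of their
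applications}, Math. USSR Izv. \textbf{14} (1980), 103--167.

\bibitem[Pe]{Pe} D.~Pecker, \emph{Un th\'eor\`eme de Harnack dans l'espace}, Bull. Sci.
Math. \textbf{118} (1994), 475--484.

\bibitem[SD]{SD} B.~Saint-Donat, \emph{Projective models of K-3 surfaces}, Amer. J. Math.
\textbf{96} (1974), 602--639.

\bibitem[St]{St} R.~Strano, \emph{A characterization of complete intersection curves in
$P^3$}, Proc. Amer. Math. Soc. \textbf{104} (1988), 711--715.

\end{thebibliography}
\end{document}
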